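\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\theoremstyle{definition}
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ii}{\mathrm{i}}

\begin{document}

\title{On commuting Tonelli Hamiltonians: two integrals suffice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two commuting Tonelli Hamiltonians on $T^*\T^n$ which are close to a pair of functions of the momenta are completely integrable, for every $n$, provided the unperturbed pair has no mirror symmetry of infinite order. This condition is generic, and it is sharp. Near a KAM torus no smallness is needed. At a non-resonant elliptic equilibrium, two commuting analytic functions with generic normal forms have a convergent Birkhoff normalization. We also prove that a nearly integrable Tonelli Hamiltonian with differentiable $\beta$-function is completely integrable, and that a nearly flat torus with differentiable stable norm is flat.
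\end{abstract}
\maketitle

\section{Introduction}

Let $\T^n=\R^n/2\pi\Z^n$ with $n\ge2$, and write the points of $T^*\T^n=\T^n\times\R^n$ as $(q,p)$. All Hamiltonians in this paper are $C^\infty$. A Hamiltonian $H$ is Tonelli if

$\bullet$ the Hessian $H_{pp}$ is positive definite everywhere;

$\bullet$ $H(q,p)/|p|\to+\infty$ as $|p|\to\infty$.

Two Hamiltonians commute if $\{H,F\}=H_q\cdot F_p-H_p\cdot F_q$ vanishes. Mather's $\alpha$-function \cite{Mat} of a Tonelli Hamiltonian is given by
\begin{equation}\label{alpha}
\alpha_H(c)=\min_u\ \operatorname*{ess\,sup}_q H(q,c+d_qu),\qquad c\in\R^n .
\end{equation}
The minimum is taken over Lipschitz functions on $\T^n$, and it is attained by a $C^1$ function \cite{CIPP}, \cite{FS}. The convex conjugate of $\alpha_H$ is Mather's $\beta$-function. Thus $\beta_H$ is differentiable if and only if $\alpha_H$ is strictly convex.

Cui and Li \cite{CL} and Zavidovique \cite{Za} proved that commuting Tonelli Hamiltonians share their weak KAM solutions and their Aubry sets. These results compare the two systems, but they do not say what either system looks like. Sorrentino \cite{So} and Butler and Sorrentino \cite{BS} obtained invariant tori from integrals, starting from $n$ independent ones. Here we ask what a single commuting partner forces. In the nearly integrable case the answer is that it forces all the missing integrals, unless a symmetry is present.

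We first describe the symmetry. Let $h(p)$ have positive definite Hessian, let $\xi\in\R^n$ be a unit vector, and put $\partial_\xi h=\xi\cdot\nabla h$. The resonance $R_\xi=\{\partial_\xi h=0\}$ is a smooth hypersurface. For $p$ near $R_\xi$, set
$$S_\xi(p)=p+t\xi,\qquad\text{where}\quad\int_0^1\partial_\xi h(p+\tau t\xi)\,d\tau=0 .$$
By the implicit function theorem, $S_\xi$ is smooth. It fixes $R_\xi$, and on each line parallel to $\xi$ it exchanges the two points at which $h$ takes a given value. For $h=\frac12|p|^2$ it is the orthogonal reflection in $\xi^\perp$.

\begin{defi}
A point $p$ is a \emph{mirror point} of a pair of functions $(h,g)$ if, for some unit vector $\xi$, we have $p\in R_\xi$ and $g\circ S_\xi-g$ vanishes to infinite order at $p$.
\end{defi}

Throughout, $B'\subset B$ are concentric closed balls in $\R^n$ with different radii. They may be arbitrarily large. We write $\|\cdot\|_{r,B}$, or $\|\cdot\|_r$, for the largest operator norm on $\T^n\times B$ of the derivatives of order at most $r$. We call $H$ \emph{integrable over} $B'$ if there is a smooth exact symplectic diffeomorphism $\Phi$, supported in $\T^n\times B$, such that $H\circ\Phi$ does not depend on $q$ on $\T^n\times B'$. The functions $p_j\circ\Phi^{-1}$ are then $n$ independent commuting integrals on $\Phi(\T^n\times B')$.

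The main result is the following.

\begin{theo}\label{t1}
Let $h(p)$, $g(p)$ be Tonelli Hamiltonians without mirror points in $B$. There are $s\in\mathbb N$ and $\e>0$ such that any Tonelli Hamiltonians $H,F$ with
$$\{H,F\}=0,\qquad \|H-h\|_{s,B}<\e,\qquad\|F-g\|_{s,B}<\e$$
are integrable over $B'$, by the same $\Phi$. Moreover, $\Phi$ tends to the identity in $C^1$ as $\e\to0$.
\end{theo}

The hypothesis is also necessary.

\begin{theo}\label{t2}
Let $p_0$ be a mirror point of the Tonelli Hamiltonians $h(p),g(p)$. Then $(h,g)$ is a limit, in $C^\infty$ on compact sets, of commuting Tonelli pairs $(H,F)$ for which $H$ has an orbit in $\T^n\times\{p_0\}$ with a positive Lyapunov exponent. In particular, $H$ has no action-angle coordinates near this orbit.
\end{theo}

\begin{rem}
For fixed $h$, the hypothesis of Theorem \ref{t1} holds for an open and dense set of $g$. Openness is part of \eqref{nu} below. At a point of $R_\xi$, the vanishing of $\partial_\xi^j(g\circ S_\xi-g)$ for $j=1,3,\dots,4n-3$ imposes $2n-1$ independent linear conditions on the jet of $g$. The pairs $(p,\xi)$ with $p\in R_\xi$ form a manifold of dimension $2n-2$, so density follows from Thom's transversality theorem.

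If $h=\frac12|p|^2$ and $g$ is analytic, there is no mirror point exactly when $g$ is invariant under no linear orthogonal reflection. An example is $g=\sum_j j(p_j-1)^2$. On the other hand, $g=h+p_n^2$ has many mirrors, and this pair admits arbitrary perturbations of the first $n-1$ degrees of freedom.
\end{rem}

\begin{rem}
In Theorem \ref{t1}, each torus $\Phi(\T^n\times\{c\})$, $c\in B'$, is a Lagrangian graph on which both flows are linear. It is therefore the Mather, Aubry and Ma\~n\'e set of class $c$ for both Hamiltonians.
\end{rem}

\begin{rem}
Poincar\'e observed that an additional integral constrains the Fourier coefficients of a perturbation on the resonances, and he used this to prove non-integrability; see \cite{Ko}. Theorem \ref{t1} is a converse to his argument. Zakharov and Schulman \cite{ZS} found a formal analogue for nonlinear waves, where one additional invariant produces others unless the dispersion law is degenerate. The use of a commutation relation inside a Newton scheme goes back to Moser \cite{Mo}.
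\end{rem}

The next two results are local, and have no smallness assumption. Let $\mathcal T$ be a KAM torus of a Hamiltonian $H$, that is, a smooth invariant Lagrangian torus on which the flow is smoothly conjugate to a Diophantine linear flow. By the Birkhoff normal form and Borel's lemma, there are symplectic coordinates with $\mathcal T=\{p=0\}$ and $H=h(p)+O(|p|^\infty)$. Every $F$ commuting with $H$ then has the form $g(p)+O(|p|^\infty)$; see Section 4. Put
$$\omega=\nabla h(0),\quad Q=h''(0),\quad\omega'=\nabla g(0),\quad Q'=g''(0).$$
If $H$ is Tonelli and $\mathcal T$ is a graph, then $Q$ is positive definite.

\begin{theo}\label{t3}
Suppose that $\{H,F\}=0$ near $\mathcal T$, that $Q$ is positive definite, and that $0$ is not a mirror point of $(h,g)$. Then $H$ and $F$ have common smooth action-angle coordinates in a neighborhood of $\mathcal T$. The last hypothesis holds, in particular, if
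\begin{equation}\label{K}
\text{no real eigenvector of $Q^{-1}Q'$ is orthogonal to both $\omega$ and $\omega'$.}
\end{equation}
\end{theo}

Now let $H,F$ be commuting real-analytic functions near $0\in\R^{2n}$. Put $I_j=\frac12(q_j^2+p_j^2)$, and suppose that $H=\omega\cdot I+O(|(q,p)|^3)$, where the components of $\omega$ are rationally independent. The formal Birkhoff normalization of $H$ turns both functions into power series $h(I)$, $g(I)$. Define $Q,\omega',Q'$ from these series as above.

\begin{theo}\label{t4}
If $\det Q\ne0$ and \eqref{K} holds, then there are real-analytic symplectic coordinates centered at $0$ in which $H$ and $F$ depend only on $I_1,\dots,I_n$.
\end{theo}

\begin{rem}
R\"ussmann \cite{Ru} obtained convergence from two commuting functions when $n=2$. For general $n$, the theorems of Vey \cite{Ve}, Ito \cite{It} and Zung \cite{Zu} assume $n$ commuting functions. Like them, Theorem \ref{t4} needs no Diophantine condition.
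\end{rem}

The method also shows that Mather's functions detect integrability.

\begin{theo}\label{t5}
Let $h(p)$ be a Tonelli Hamiltonian. There are $s\in\mathbb N$ and $\e>0$ with the following property. If $H$ is Tonelli, $\|H-h\|_{s,B}<\e$, and $\alpha_H$ is not constant on any segment in $B$, then $H$ is integrable over $B'$. This applies, in particular, if $\beta_H$ is differentiable. Again $\Phi$ tends to the identity in $C^1$ as $\e\to0$.
\end{theo}

\begin{theo}\label{t6}
Every flat metric on $\T^n$ has a $C^s$ neighborhood, with $s$ depending only on $n$, in which every smooth Riemannian metric whose stable norm on $H_1(\T^n,\R)$ is differentiable away from $0$ is flat.
\end{theo}

\begin{rem}
Massart and Sorrentino \cite{MS} asked whether regularity of $\beta_H$ implies integrability. On $\T^2$ they proved that $\beta_H$ is differentiable if and only if the phase space is foliated by continuous invariant Lagrangian graphs. Bangert \cite{Ba} proved that a two-torus with the stable norm of a flat metric is flat. For $n\ge3$, Osuna \cite{Os} needed a further assumption on the stable norm on $H_{n-1}$; see \cite{FLS} for a recent account. Theorems \ref{t5} and \ref{t6} hold in every dimension. Unlike the results on $\T^2$, they are perturbative, and we make no claim far from integrable systems.
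\end{rem}

\section{Proof of Theorem 1}

We write $[f](p)$ for the mean of $f$ over $\T^n$, and $f_k(p)$ for its Fourier coefficients. Constants $C$ may depend on $n$, on the bound $A$ below and on fixed orders of differentiation. They never depend on $\e$ or $k$.

We first show that a Newton scheme converges unless it meets a large Fourier coefficient on a resonance. Such a coefficient creates a pendulum. The oscillations of this pendulum force a mirror symmetry on every first integral.

\begin{defi}
Fix an integer $r\ge3$ and $0<\sigma<1$. Let $H$ be defined on $\T^n\times B$, and put $f=H-[H]$. An \emph{obstruction} for $H$ is a triple $(\e,k,p_0)$, with $k\in\Z^n\setminus\{0\}$, such that, for $\delta=\e^\sigma$, the ball $B(p_0,\delta)$ lies in $B$ and
$$\|f\|_{r,B(p_0,\delta)}\le\e,\qquad |k|\le\delta^{-1},\qquad k\cdot\nabla[H](p_0)=0,\qquad|f_k(p_0)|\ge\delta\e .$$
\end{defi}

\begin{prop}\label{newton}
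Given $r$ and $\sigma$, there are $s\ge r$ and $b>0$ such that the following holds for each $A\ge1$ and all sufficiently small $\e_0>0$. Suppose that the radii $R'<R$ of $B',B$ satisfy $R'\ge\e_0^b$ and $R-R'\ge\e_0^b$, and that on $\T^n\times B$
$$\|H\|_s\le A,\qquad H_{pp}\ge A^{-1},\qquad\|H-[H]\|_r\le\e_0 .$$
Then there is a smooth exact symplectic diffeomorphism $\Phi$, supported in the interior of $\T^n\times B$ and with $\|\Phi-\id\|_r\le\e_0^{1/2}$, such that either $H\circ\Phi$ has an obstruction with $\e\le\e_0$, or $H\circ\Phi$ is independent of $q$ on $\T^n\times B'$.
\end{prop}

\begin{proof}
Put
$$\kappa=1+\frac\sigma4,\qquad a=\frac{\sigma}{4(2n+r+7)},\qquad b=\frac a2,$$
$$\e_j=\e_0^{\kappa^j},\qquad K_j=\e_j^{-a},\qquad L_j=K_j^{1/\kappa}.$$
Thus $L_{j+1}=K_j$. Let $D_j$ be the concentric ball of radius $R'+2^{-j}(R-R')$. For small $\e_0$, the radii of $D_j$ and $D_{j+1}$ differ by more than $5A/L_j$.

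Assume that the first alternative never occurs. Starting from $\Phi_0=\id$, we construct $H_j=H\circ\Phi_j$ with $\|\Phi_j-\id\|_r\le\e_0^{1/2}$ and
\begin{equation}\label{ind}
\|H_j-[H_j]\|_{r,D_j}\le\e_j,\qquad\|H_j\|_{i+2,B}\le M_i^{j+1}L_j^i\quad(i\ge0).
\end{equation}
Here and below, $M_i$ denotes constants that depend on $i$, $A$ and $\|H\|_{i+n+2}$, but not on $j$.

\emph{The cohomological equation.} Fix $j$, and write $K=K_j$, $L=L_j$, $h=[H_j]$, $f=H_j-h$. Then $h''\ge(2A)^{-1}$. Let $\e$ be any positive number with $\|f\|_{r,D_j}\le\e\le\e_j$. Let $D'$ be $D_j$ with its radius reduced by $3A/L$.

For $0<|k|\le K$, put $\xi=k/|k|$ and $u=\partial_\xi h$. If $p\in D'$ and $|u(p)|\le1/L$, there is a unique $t=t(p)$ with $|t|\le2A/L$ and $u(p+t\xi)=0$. The point $p+t\xi$ is at distance at least $1/L\ge\e^\sigma$ from $\partial D_j$, and $K\le\e^{-\sigma}$. Since there is no obstruction, $|f_k(p+t\xi)|\le\e^{1+\sigma}$.

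Take an even cutoff $0\le\psi\le1$, supported in $(-1,1)$ and equal to $1$ near $0$. On $D'$ define
$$\rho_k(p)=\psi(Lu)f_k(p+t\xi),\qquad\chi_k=\frac{f_k-\rho_k}{\ii|k|u}.$$
The quotient is smooth, because
\begin{equation}\label{div}
\ii|k|\chi_k=\frac{1-\psi(Lu)}{u}f_k+\psi(Lu)\,\frac{\int_0^1\partial_\xi f_k(p+\tau t\xi)\,d\tau}{\int_0^1\partial_\xi u(p+\tau t\xi)\,d\tau}.
\end{equation}
Let $\zeta(p)$ be supported in $D'$ and equal to $1$ on $D_{j+1}$, with $\|\zeta\|_i\le CL^i$. Put $\chi=\zeta\sum_{0<|k|\le K}\chi_ke^{\ii k\cdot q}$. This is a real function, and
\begin{equation}\label{chi}
\|\chi\|_0\le CK^{n+1}\e,\qquad\|\chi\|_i\le M_i^{j+1}L^{i+n+2}.
\end{equation}
The first bound follows from $|\chi_k|\le CL\e$. For the second, differentiate \eqref{div}. By \eqref{ind}, the derivatives of order $l$ of $\partial_\xi u$, of $dt$ and of the cutoffs are at most $M_l^{j+1}L^l$. The sum over $k$ is controlled by $|k|^{l'}\|f_k\|_l\le C\|H_j\|_{l+l'}$, with $n+1$ powers of $|k|$ used for convergence.

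\emph{The change of coordinates.} Let $\mathcal S$ be a standard smoothing operator at frequency $K$, so that
$$\|\mathcal S\chi\|_i\le CK^i\|\chi\|_0,\qquad\|\chi-\mathcal S\chi\|_1\le CK^{1-i}\|\chi\|_i .$$
Let $\Psi_j$ be the time-one map of the Hamiltonian $\tilde\chi=\zeta\,\mathcal S\chi$, and put $\Phi_{j+1}=\Phi_j\circ\Psi_j$. For every $i$,
\begin{equation}\label{psi}
\|\tilde\chi\|_i\le CK^{i+n+1}\e,\qquad\|\Psi_j-\id\|_i\le CK^{i+n+2}\e .
\end{equation}
The sum over $j$ of the bounds for $\|\Psi_j-\id\|_r$ is $O(\e_0^{3/4})$, so $\|\Phi_{j+1}-\id\|_r\le\e_0^{1/2}$. Also $\|\Psi_j-\id\|_{i+2}\le CK^i$. The chain rule then gives the second inequality of \eqref{ind} for $j+1$.

On $\T^n\times D_{j+1}$, Taylor's formula gives
$$H_{j+1}-h=f-\nabla h\cdot\partial_q\tilde\chi+O\big(\e\|\tilde\chi\|_1+\|\tilde\chi\|_2^2\big),$$
while
$$f-\nabla h\cdot\partial_q\chi=\sum_{0<|k|\le K}\rho_ke^{\ii k\cdot q}+\sum_{|k|>K}f_ke^{\ii k\cdot q}.$$
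Estimate the last sum by \eqref{ind}, and $\tilde\chi-\chi$ by \eqref{chi}. For $f^+=H_{j+1}-[H_{j+1}]$ we obtain
$$\|f^+\|_{0,D_{j+1}}\le M_i^{j+1}K^{2n+6}\big(\e^{1+\sigma}+(L/K)^i\big).$$
Fix $l$ with $(1+\sigma)(1-r/l)\ge1+3\sigma/4$. We have $\|f^+\|_l\le M_l^{j+1}K^l$, and $D_{j+1}$ has radius at least $1/K$. Interpolation gives
$$\|f^+\|_{r,D_{j+1}}\le M_l^{j+1}K^r\|f^+\|_{0,D_{j+1}}^{1-r/l}.$$
Suppose that $(L/K)^i\le\e^2$ and $2(M_iM_l)^{j+1}\le K$. Since $K\le\e^{-a}$, it follows that
\begin{equation}\label{gain}
\|f^+\|_{r,D_{j+1}}\le K^{2n+r+7}\e^{1+3\sigma/4}\le\e^{1+\sigma/2}.
\end{equation}

\emph{Convergence.} First take $\e=\e_j$. Fix $i$ with $a(1-1/\kappa)i\ge2$, and put $s=\max(i,l)+n+2$. If $\e_0$ is small, both conditions for \eqref{gain} hold for all $j$. This completes the induction.

Next suppose that, for some $N\ge1$, we have $\|H_j-[H_j]\|_{r,D_j}\le\e_j^N$ for all large $j$. The construction does not depend on the choice of $\e$ or $i$. Apply the estimates with $\e=\e_j^N$ and $a(1-1/\kappa)i\ge2N$. Then \eqref{gain} holds for all large $j$, and it replaces $N$ by $N(1+\sigma/2)/\kappa$. Hence the assumption holds for every $N$. By \eqref{psi}, $\sum_j\|\Psi_j-\id\|_i<\infty$ for every $i$. So $\Phi_j$ converges in $C^\infty$, and its limit satisfies the second alternative.
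\end{proof}

We now study an obstruction $(\e,k,p_0)$ for a Hamiltonian with $\|H\|_r\le A$ and $H_{pp}\ge A^{-1}$. Until the end of Proposition \ref{mirror}, write
$$h=[H],\qquad f=H-h,\qquad\xi=k/|k|,\qquad\mu=\sqrt\e .$$
Let $\mathsf T\subset\T^n$ be the subtorus tangent to $\xi^\perp$, and let $\mathsf M$ denote averaging over translations by $\mathsf T$. A $\mathsf T$-invariant function of $q$ is a periodic function of $x=\xi\cdot q$, with a period between $2\pi\delta$ and $2\pi$ determined by $\xi$.

\begin{lem}\label{pend}
There is $p_1\in B(p_0,\delta/4)$ such that $\omega=\nabla h(p_1)$ is orthogonal to $\xi$ and the following hold, with $\gamma=C^{-1}\delta^2$.

(i) For every smooth $\varphi$, the equation $\omega\cdot\partial_q\chi=\varphi-\mathsf M\varphi$ has a solution with $\|\chi\|_i\le C\gamma^{-1}\|\varphi-\mathsf M\varphi\|_{i+2n+2}$.

(ii) The function $V(x)=\mathsf Mf(q,p_1)$ satisfies
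$$|V|\le\e,\qquad|V'|\le\e,\qquad\max V-\min V\ge\tfrac34\delta\e .$$
\end{lem}

\begin{proof}
The image of $B(p_0,\delta/4)$ under $\nabla h$ contains a ball of $\xi^\perp$ of radius $C^{-1}\delta$. If $l\in\Z^n\setminus\R k$, its projection to $\xi^\perp$ has length $|l\wedge k|/|k|\ge\delta$. So the set $\{|l\cdot\omega|<\gamma|l|^{-n-1}\}$ occupies a fraction at most $C\gamma\delta^{-2}|l|^{-n-1}$ of that ball. If $\gamma/\delta^2$ is a small constant, some $\omega$ avoids all these sets. Fourier series give (i).

The function $V$ has mean zero, and it has the Fourier coefficient $f_k(p_1)$, whose modulus is at least $\delta\e-\delta\e/4$. This gives (ii).
\end{proof}

For a pair $(\bar h,\bar g)$, put
$$\Delta_\xi(\bar h,\bar g)=(\bar g\circ S_\xi-\bar g)\,\partial_\xi\bar h,$$
where $S_\xi$ is the reflection of $\bar h$. At a zero of $\partial_\xi\bar h$, this function is flat if and only if $\bar g\circ S_\xi-\bar g$ is flat. Its $m$-jet there depends continuously on $\xi$ and on the $(m+1)$-jets of $\bar h$ and $\bar g$.

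\begin{prop}\label{mirror}
Let $m\ge1$, $N=4m+8$, $\sigma=1/(8N)$ and $r=m+3+N(2n+4)$. In the situation above, suppose that $\{H,F\}=0$, that $\|F\|_r\le A$, and that $\e$ is small in terms of $A$ and $m$. Then there are $q_*\in\T^n$, $p_*\in B(p_0,\delta)$ and functions $\bar h,\bar g$ near $p_*$ such that:

(i) the $(m+1)$-jets of $\bar h-\mathsf MH(q_*,\cdot)$ and $\bar g-\mathsf MF(q_*,\cdot)$ at $p_*$ are $O(\mu)$;

(ii) $\partial_\xi\bar h(p_*)=0$, and the $m$-jet of $\Delta_\xi(\bar h,\bar g)$ at $p_*$ is $O(\e)$.
\end{prop}

\begin{proof}
Put $\theta=\mu/\gamma$. For small $\e$ we have $\mu\le\theta\le\e^{1/4}\ll\delta$.

\emph{Averaging.} Let $H_0=H$. For $0\le j<N$, solve $\omega\cdot\partial_q\chi_j=H_j-\mathsf MH_j$ by Lemma \ref{pend}, with $p$ as a parameter. Let $\phi_j^t$ be the Hamiltonian flow of $\chi_j$, and put $H_{j+1}=H_j\circ\phi_j^1$. Each step costs at most $2n+4$ derivatives. We estimate the result on two scales.

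In the variables $(q,p)$, induction gives $H_j-h=O(\e\gamma^{-j})$ and $\chi_j=O(\e\gamma^{-j-1})$. Since $\e\gamma^{-N}\le C\e^{3/4}$, the map $\Psi=\phi_0^1\circ\dots\circ\phi_{N-1}^1$ is defined on $\T^n\times B(p_1,\delta/4)$, and
\begin{equation}\label{close}
\|\Psi-\id\|_{m+2}\le C\e^{3/4}.
\end{equation}

In the variables $(q,y)$, where $p=p_1+\mu y$ and $y$ is bounded, write
$$H_j=h(p_1)+\mu\,\omega\cdot y+\e W_j(q,y).$$
The function $W_0$ is bounded in $C^r$. Suppose that $W_j$ is bounded and $W_j-\mathsf MW_j=O(\theta^j)$. In these variables $\phi_j^t$ is the flow of $\chi_j/\mu$, so it is $O(\theta^{j+1})$-close to the identity. Hence
$$W_{j+1}=W_j\circ\phi^1_j-\int_0^1(W_j-\mathsf MW_j)\circ\phi_j^t\,dt=\mathsf MW_j+O(\theta^{j+1}).$$
Therefore, in the $C^1$ norm on $|y|\le1$,
\begin{equation}\label{W}
W_N-\mathsf MW_N=O(\theta^N),\qquad\mathsf MW_N=\tfrac12h''(p_1)y\cdot y+\frac{V(x)}\e+O(\theta).
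\end{equation}

Put $\bar H=\mathsf M(H\circ\Psi)$ and $\bar F=\mathsf M(F\circ\Psi)$. Averaging the commutation relation gives, for $|p-p_1|\le\mu$,
\begin{equation}\label{almost}
\{\bar H,\bar F\}=-\mathsf M\{H\circ\Psi-\bar H,\ F\circ\Psi\}=O(\theta^N).
\end{equation}
Let $x_*=\xi\cdot q_*$ be a global minimum point of $V$, and let $x^*\in(x_*,x_*+2\pi)$ be a global maximum point. Set $\bar h=\bar H(q_*,\cdot)$ and $\bar g=\bar F(q_*,\cdot)$. The function $\bar h$ is uniformly convex, by \eqref{close}. By \eqref{W} and $\omega\cdot\xi=0$, the function $\partial_\xi\bar h$ has a zero $p_*$ with $|p_*-p_1|\le C\theta\mu$. Assertion (i) follows from \eqref{close}.

\emph{Oscillations.} Take a line parallel to $\xi$ through a point $p\in B(p_*,\e)$, and parametrize it as $p+t\xi$. Over this line, $\bar H$ and $\bar F$ are functions of $(x,t)$, and their Poisson bracket is their Jacobian in these two variables. The term $\omega\cdot y$ is constant on the line.

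Let $E$ be the maximum of $\bar h$ on the chord cut out by $B(p_*,\e)$. Consider the rectangle
$$x_*\le x\le x^*,\qquad|t|\le\mu/2 .$$
By \eqref{W}, the quantity $\mathsf MW_N-\e^{-1}\min V$ is at most $C\theta$ on the chord in the side $x=x_*$. It is at least $C^{-1}$ on the sides $t=\pm\mu/2$, and at least $\frac34\delta-C\theta$ on the side $x=x^*$. So $\bar H>E$ on these three sides.

Let $\psi$ be smooth and supported in $(-\infty,E)$, with $|\psi|\le1$. Apply Stokes' formula to $\bar F\,\psi(\bar H)\,d\bar H$ on the rectangle. Only the side $x=x_*$ contributes to the boundary integral. If $p_\pm(e)$ are the two points of the line at which $\bar h=e$, then \eqref{almost} gives
$$\Big|\int\psi(e)\big(\bar g(p_+(e))-\bar g(p_-(e))\big)\,de\Big|\le C\theta^N .$$
The reflection $S_\xi$ exchanges $p_+(e)$ and $p_-(e)$. Taking the supremum over $\psi$, we find that the integral of $|\Delta|$ over the chord is $O(\theta^N)$, where $\Delta=\Delta_\xi(\bar h,\bar g)$.

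Now integrate over all the chords. The mean of $|\Delta|$ over $B(p_*,\e)$ is at most $C\theta^N/\e\le C\e^{m+1}$. The functions $\bar h,\bar g$ are bounded in $C^{m+2}$, so $\Delta$ is bounded in $C^{m+1}$. Taylor's formula and the equivalence of norms on polynomials of degree at most $m$ give
$$\sum_{i\le m}\e^i|D^i\Delta(p_*)|\le C\e^{m+1}.$$
This proves (ii).
\end{proof}

From now on, $h$ again denotes the unperturbed Hamiltonian.

\begin{cor}\label{main}
Suppose that $h''>0$ on a closed ball $B_0$, and that $(h,g)$ has no mirror point in $B_0$. Then there are $r$, $\sigma$ and $\nu>0$ such that the following holds for each $A$ and all small $\e_0$. Let $B'\subset B\subset B_0$ and $H$ satisfy the hypotheses of Proposition \ref{newton}, and suppose that on $\T^n\times B$
$$\{H,F\}=0,\qquad\|H-h\|_r\le\nu/2,\qquad\|F-g\|_r\le\nu/2 .$$
Then $H$ and $F$ are integrable over $B'$ by the same $\Phi$, and $\|\Phi-\id\|_r\le\e_0^{1/2}$.
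\end{cor}

\begin{proof}
Consider the pairs $(p,\xi)$, with $p\in B_0\cap R_\xi$, at which the $m$-jet of $\Delta_\xi(h,g)$ vanishes. As $m$ grows, they form a decreasing sequence of compact sets with empty intersection. So one of these sets is empty. For this $m$, compactness gives $\nu>0$ such that
\begin{equation}\label{nu}
\max_{i\le m}|D^i\Delta_\xi(\bar h,\bar g)(p)|\ge\nu
\end{equation}
whenever $p\in B_0$, $\partial_\xi\bar h(p)=0$, and the $(m+1)$-jets of $\bar h,\bar g$ at $p$ are within $\nu$ of those of $h,g$.

Choose $r,\sigma$ as in Proposition \ref{mirror}, and let $\Phi$ be given by Proposition \ref{newton}. The functions $H\circ\Phi$ and $F\circ\Phi$ commute and are bounded in $C^r$. They are $O(\e_0^{1/2})$-close to $H$ and $F$ in $C^{r-1}$. If $H\circ\Phi$ had an obstruction, Proposition \ref{mirror} would contradict \eqref{nu} for small $\e_0$.

Thus $H\circ\Phi=\tilde h(p)$ on $\T^n\times B'$, with $\tilde h''>0$. There the commutation relation reads $(k\cdot\nabla\tilde h)(F\circ\Phi)_k=0$. Each resonance is nowhere dense, so $(F\circ\Phi)_k=0$ for all $k\ne0$.
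\end{proof}

Theorem \ref{t1} is the case $B=B_0$.

\section{Proof of Theorem 2}

Let $p_0\in R_\xi$, and suppose that $g\circ S_\xi-g$ is flat at $p_0$. Take a compactly supported cutoff $\zeta$ which equals $1$ near $0$, and replace $g$ by
$$g+\tfrac12\,\zeta\big((p-p_0)/\varrho\big)\,(g\circ S_\xi-g).$$
By flatness, the correction tends to $0$ in $C^\infty$ as $\varrho\to0$. The new function is invariant under $S_\xi$ near $p_0$. Next compose $h$ and $g$ with a rotation about $p_0$, arbitrarily close to the identity, so that $\xi$ becomes parallel to some $k\in\Z^n\setminus\{0\}$. Both functions remain Tonelli.

Let $J$ be the orthogonal projection of $p$ to $\xi^\perp$. By the Morse lemma with parameters, there are coordinates $(y,J)$ near $p_0$ in which $h=h_0(J)+y^2$ and $S_\xi(y,J)=(-y,J)$. Whitney's theorem on even functions gives a smooth $G$, defined near $(h(p_0),J(p_0))$, such that $g=G(h,J)$ on a neighborhood $U$ of $p_0$.

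Let $\zeta_1(p)$ be compactly supported in $U$ and equal to $1$ near $p_0$. For small $t>0$, put
$$H=h+t\zeta_1(p)\cos(k\cdot q),\qquad F=\begin{cases}G(H,J),&p\in U,\\ g,&p\notin U.\end{cases}$$
These are smooth Tonelli Hamiltonians, and they tend to $h,g$ as $t\to0$. They commute, because $\{H,J\}=0$.

The set $\{p=p_0,\ k\cdot q\in2\pi\Z\}$ is invariant under the flow of $H$. Along it, the variation $X$ of $k\cdot q$ satisfies $\ddot X=t\,(h''(p_0)k\cdot k)\,X$. So there is a positive Lyapunov exponent. In action-angle coordinates the derivative of the flow grows at most linearly. This proves Theorem \ref{t2}.

\section{Proof of Theorem 3}

Use the coordinates in which $H=h(p)+O(|p|^\infty)$, and expand $F$ in powers of $p$. Suppose that all terms of degree less than $d$ are independent of $q$. The part of $\{H,F\}=0$ of degree $d$ then says that $\omega\cdot\partial_q$ annihilates the term of degree $d$. So this term is independent of $q$ too. Thus $F=g(p)+O(|p|^\infty)$, with $g=[F]$.

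The set of mirror points is closed. Hence it misses a small closed ball $B_0$ about $0$, on which $h''>0$. Take $r,\sigma,\nu$ from Corollary \ref{main}, and $s,b$ from Proposition \ref{newton}. For small $\varrho$, let
$$B'=B(0,\varrho),\qquad B=B(0,2\varrho),\qquad\e_0=\varrho^{1/b}.$$
The bounds $\|H\|_{s,B}\le A$ and $H_{pp}\ge A^{-1}$ hold with $A$ independent of $\varrho$. The norms $\|H-h\|_{r,B}$ and $\|F-g\|_{r,B}$ are $O(\varrho^\infty)$. So Corollary \ref{main} applies for small $\varrho$. Since $b<1/2$, we have $\e_0^{1/2}=o(\varrho)$, and $\Phi(\T^n\times B')$ is a neighborhood of $\mathcal T$.

Finally, $\partial_\xi(g\circ S_\xi-g)=-2\partial_\xi g$ on $R_\xi$. If $0$ is a mirror point in the direction $\xi$, the restriction of $\partial_\xi g$ to $R_\xi$ is therefore flat at $0$. Then $\xi\cdot\omega=\xi\cdot\omega'=0$, and $Q'\xi$ is a multiple of $Q\xi$. This is excluded by \eqref{K}, and Theorem \ref{t3} is proved.

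\section{Proof of Theorem 4}

Use complex coordinates $z_j,w_j$, with $w_j=\bar z_j$ at real points and $I_j=z_jw_j$. In this section, $[\,\cdot\,]$ is the average over the torus action generated by $I$. After finitely many steps of Birkhoff normalization, $H-[H]$ vanishes to an order $N$ which we choose below. Put
$$h=[H],\qquad g=[F],\qquad f=H-h,\qquad e=F-g .$$
Since $\det Q\ne0$, we can use $\Omega=\nabla h(I)$ as a coordinate in place of $I$.

For a real unit vector $\xi$, put $u=\xi\cdot\Omega$ and $v=\xi\cdot\nabla g(I)$. By \eqref{K} and the compactness of the sphere,
\begin{equation}\label{uv}
|v|+\big|d(v|_{u=0})\big|\ge C^{-1}\quad\text{on the complex hyperplane }u=0,
\end{equation}
uniformly in $\xi$, for $\Omega$ near $\omega$. This inequality persists under $C^3$-small changes of $h$ and $g$.

\begin{lem}\label{hol}
(i) Let $\varphi$ and $v$ be holomorphic on a ball of small radius $\eta$ about $0$ in $\mathbb C^d$, with $|v(0)|+|dv(0)|\ge C^{-1}$ and $|D^2v|\le C$. Then $|\varphi(0)|\le C'\eta^{-1}\sup|v\varphi|$.

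(ii) For $-1<t<1$, the unit ball of $\mathbb C^n$ retracts onto its slice $\{\zeta_1=t\}$ by a holomorphic map which commutes with complex conjugation.
\end{lem}

\begin{proof}
(i) If $|v(0)|\ge\eta|dv(0)|/4$, divide by $v(0)$. Otherwise restrict to a complex line on which $dv(0)$ attains its norm. On the circle of radius $\eta/2$ we have $|v|\ge\eta/C'$, and the maximum principle applies.

(ii) Take the map
$$(\zeta_1,\zeta')\mapsto\Big(t,\ \frac{1-t^2}{1-t\zeta_1}\,\zeta'\Big).$$
It sends the ball into the slice, because $(1-t^2)(1-|\zeta_1|^2)\le|1-t\zeta_1|^2$.
\end{proof}

We work on the domains
$$\mathcal D(R,\rho)=\{|z_j|<R,\ |w_j|<R,\ |\Omega-\omega|<\rho\},$$
with $\rho$ so small that $|I_j|<R^2/4$ there. A bounded holomorphic function $\varphi$ on this domain has the Fourier expansion
$$\varphi=\sum_{k\in\Z^n}\varphi_k(I)\,z^{k_+}w^{k_-},\qquad|\varphi_k|\le R^{-|k|_1}\sup|\varphi|,$$
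where $k_\pm$ are the positive and negative parts of $k$. To see the bound, evaluate the $k$-th component with $|z_j|$ close to $R$ when $k_j\ge0$, and with $|w_j|$ close to $R$ when $k_j<0$. Conversely, such bounds on the coefficients bound the sum on $\mathcal D(R-\eta,\rho)$, with the loss of a factor $C\eta^{-n}$. Brackets with $h$ and $g$ multiply $\varphi_k$ by $\ii|k|u$ and $\ii|k|v$, up to a common sign, where $\xi=k/|k|$.

We describe one Newton step. Suppose that $H,F$ are bounded on $\mathcal D(R,\rho)$, and that $|f|\le\e$ there. Write $X\lesssim Y$ if $|X|\le C\eta^{-C_n}Y$ after $R$ and $\rho$ have been reduced by a fixed multiple of $\eta$. The exponent $C_n$ depends only on $n$. Fourier coefficients are measured with the weight $R^{|k|_1}$, for the reduced value of $R$.

By Cauchy's estimates, $\{h,e\}=-\{f,F\}\lesssim\e$. Divide each coefficient by $u$, using Lemma \ref{hol}(i). This gives $e\lesssim\e$, and hence
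$$\{h,e\}+\{f,g\}=-\{f,e\}\lesssim\e^2 .$$
On the hyperplane $u=0$, the $k$-th coefficient of the first term vanishes. Thus $vf_k\lesssim\e^2$ there. By \eqref{uv} and Lemma \ref{hol}(i), $f_k\lesssim\e^2$ on $u=0$.

If this hyperplane meets the reduced $\Omega$-ball, let $r_k$ be the composition of $f_k$ with the retraction of Lemma \ref{hol}(ii). Otherwise let $r_k=0$. In both cases $r_k\lesssim\e^2$, and $(f_k-r_k)/u$ is holomorphic and $\lesssim\e$. These quotients define a real-analytic function $\chi\lesssim\e$ with $f+\{h,\chi\}\lesssim\e^2$. If $\e$ is smaller than a fixed power of $\eta$, the time-one map $\Psi$ of $\chi$ satisfies
$$\Psi-\id\lesssim\e,\qquad H\circ\Psi-h\lesssim\e^2,\qquad F\circ\Psi-F\lesssim\e .$$
The new averages differ from $h,g$ by $\lesssim\e$ in $C^3$. So the new frequency coordinate is $C^1$-close to the old one, and changing to it costs one more reduction of $\rho$.

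Start from $R=\tau$ and $\rho=\tau^3$, so that $\e_0=O(\tau^N)$. At step $j$ take $\eta_j=C^{-1}2^{-j}\tau^3$, with the constant chosen so that the total reduction is at most $\tau^3/2$. Then
$$\e_{j+1}\le C(2^j\tau^{-3})^{C_n}\e_j^2 .$$
Choose $N$ large in terms of $n$, and then $\tau$ small. The sequence $\e_j$ converges to $0$ superexponentially, and $\sum_j\eta_j^{-C_n}\e_j=o(\tau^3)$. Hence \eqref{uv} and the bounds on $h,g$ hold at every step, with uniform constants.

The composed maps converge, on a complex neighborhood of $0$, to a real-analytic symplectic map $\Phi$. Both $H\circ\Phi$ and $F\circ\Phi$ are functions of $I$. The point $\Phi(0)$ is a critical point of $H$ near the non-degenerate critical point $0$, so $\Phi(0)=0$. This proves Theorem \ref{t4}.

\section{Proof of Theorem 5}

We show that an obstruction produces an exactly flat piece of $\alpha$. A step in the proof is that subsolutions vary little along the fast angles of a simple resonance. Estimates of this kind are used in the study of Arnold diffusion; compare \cite{BKZ}.

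\begin{prop}\label{flat}
Let $r=2n+3$ and $\sigma=1/(12n+18)$. Let $H$ be Tonelli, with $\|H\|_r\le A$ and $H_{pp}\ge A^{-1}$ on $\T^n\times B$. If $H$ has an obstruction $(\e,k,p_0)$, with $\e$ small in terms of $A$, then $\alpha_H$ is constant on a segment in $B$ parallel to $k$.
\end{prop}

\begin{proof}
Use the notation of Lemma \ref{pend}; in particular, $h=[H]$. Put $\e'=\e/\gamma$, and note that $\e'^2=o(\delta\e)$. Solve $\omega\cdot dw=V-f(\cdot,p_1)$ on $\T^n$, with $\|w\|_1\le C\e'$. Then
\begin{equation}\label{w}
H(q,p_1+dw)=h(p_1)+V+O(\e'^2),\qquad H_p(q,p_1+dw)=\omega+O(\e').
\end{equation}
Let $|v|\le\mu$. The function $y\mapsto(\omega+v)\cdot y-H(q,p_1+dw+y)$ is concave on $\R^n$, and uniformly concave on $|y|\le\delta/2$. Its gradient at $0$ is $O(|v|+\e')$. Hence, for all $y\in\R^n$,
\begin{equation}\label{leg}
(\omega+v)\cdot y\le H(q,p_1+dw+y)-h(p_1)-V+C(|v|^2+\e'^2).
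\end{equation}

By \eqref{alpha}, $\alpha_H(p)$ lies between the minimum and the maximum of $H(\cdot,p)$. So $|\alpha_H-h|\le\e$ on $B(p_0,\delta)$. It follows that the convex function $\alpha_H$ attains its minimum over the line $p_1+\R\xi$ at a point $c=p_1+\tau\xi$ with $|\tau|\le C\mu$.

Let $u\in C^1(\T^n)$ satisfy $H(q,c+du)\le\alpha_H(c)$. On $\R^n$, put $U=\tau\,\xi\cdot q+u-w$. Then $c+du=p_1+dw+dU$, and $U$ is periodic along each hyperplane $x=\mathrm{const}$. Insert $y=dU$ and $v=0$ in \eqref{leg}, and average over a hyperplane on which $V$ is maximal. This gives
\begin{equation}\label{low}
\alpha_H(c)\ge h(p_1)+\max V-C\e'^2 .
\end{equation}
Since $\alpha_H(c)\le h(p_1)+\e$, \eqref{leg} also gives
\begin{equation}\label{one}
(\omega+v)\cdot dU\le C\e\qquad(|v|\le\mu).
\end{equation}

\emph{Oscillation along hyperplanes.} We claim that $U$ oscillates by at most $C\delta^2\mu$ on each hyperplane $x=\mathrm{const}$.

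Let $\varphi\ge0$ be a standard bump on $\T^n$ of height $1$ and radius $\delta^2$, centered at a point of $\mathsf T$. The volume of $\mathsf T$ is at most $C/\delta$, so $\mathsf M\varphi\ge C^{-1}\delta^{2n}$ on $\mathsf T$. By Lemma \ref{pend}(i), the integral of $\varphi-\mathsf M\varphi$ along any orbit segment of the linear flow $\omega$ is $O(\delta^{-4n-6})$. Therefore every orbit segment in $\mathsf T$ of duration $C\delta^{-6n-6}$ is $\delta^2$-dense. This also holds in the intrinsic metric of $\mathsf T$, because distinct sheets of $\mathsf T$ are at least $2\pi\delta$ apart.

By the choice of $\sigma$, the time $T=\delta^2/\mu=\delta^{-6n-7}$ is long enough. Given $q,q'$ on one hyperplane, we can thus find $t\in[T,2T]$ and $v\in\xi^\perp$, with $|v|\le\mu$, such that $q+t(\omega+v)$ equals $q'$ modulo the periods in $\xi^\perp$. By \eqref{one}, $U(q')-U(q)\le CT\e=C\delta^2\mu$. This proves the claim.

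\emph{Changing the cohomology class.} Let $x_*$ be a global minimum point of $V$. On the band $|x-x_*|\le\delta/4$ we have $V\le\max V-\delta\e/2$. Let $|\lambda|=C_1^{-1}\delta^{1/2}\mu$, where $C_1$ is a large constant. By \eqref{w}, \eqref{low} and $\omega\cdot\xi=0$,
\begin{equation}\label{band}
H(q,p_1+dw+\lambda\xi)\le h(p_1)+V+C(\lambda^2+\e'^2)\le\alpha_H(c)
\end{equation}
on the band.

Let $U_\pm$ be the means of $U$ on the two sides $x=x_*\pm\delta/4$, and put $\Lambda=U_-+\lambda(x-x_*)$. Suppose first that $U_+\le U_-$, and take $\lambda>0$. Since $\delta^2\mu=o(\lambda\delta)$, for all small $t>0$ we have $\Lambda<U$ on the left side and $\Lambda>U+t$ on the right side. So the function
$$\tilde U=\min\big(\max(U,\Lambda),\,U+t\big)$$
equals $U$ near the left side and $U+t$ near the right side. If $U_+>U_-$, take $\lambda<0$ and a small $t<0$, and exchange $\min$ and $\max$. The same conclusion holds.

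The band projects to an embedded collar of a translate of $\mathsf T$. Consider the $1$-form equal to $p_1+dw+d\tilde U$ on this collar, and to $c+du$ elsewhere. It is bounded and closed, and its class is $c+t'\xi$ with $t'\ne0$ proportional to $t$. Almost everywhere, $d\tilde U$ equals $dU$ or $\lambda\xi$. By \eqref{band} and \eqref{alpha}, $\alpha_H(c+t'\xi)\le\alpha_H(c)$. Since $c$ minimizes the convex function $\alpha_H$ on this line, $\alpha_H$ is constant between $c$ and $c+t'\xi$.
\end{proof}

Now apply Proposition \ref{newton} with these values of $r$ and $\sigma$. The map $\Phi$ is $C^3$-close to the identity and supported in $\T^n\times B$, so $H\circ\Phi$ is Tonelli. Two Tonelli Hamiltonians related by an exact symplectic diffeomorphism isotopic to the identity have the same $\alpha$-function \cite{PPS}, \cite{Be}. By Proposition \ref{flat}, $H\circ\Phi$ has no obstruction with $\e\le\e_0$. Hence it is independent of $q$ on $\T^n\times B'$, and Theorem \ref{t5} is proved.

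\section{Proof of Theorem 6}

Let $h$ and $H$ be the kinetic energies of the flat metric and of the nearby metric. Then $\beta_H$ is half the square of the stable norm, so it is differentiable. Choose $B'$ containing $\{h\le1\}$, and apply Theorem \ref{t5}. The value of $s$ in its proof depends only on $n$.

Since $\Phi$ is $C^1$-close to the identity, the tori $\Phi(\T^n\times\{c\})$, $c\in B'$, are invariant Lagrangian graphs which cover the level $\{H=\frac12\}$. Orbits on such graphs minimize the action in the universal cover. So the metric has no conjugate points. By the theorem of Burago and Ivanov \cite{BI}, a Riemannian torus without conjugate points is flat. This proves Theorem \ref{t6}.

\end{document}
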